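\documentclass[12pt]{article}
\usepackage{a4wide}
\usepackage{amsmath,amssymb}

\newcommand{\ceil}[1]{\left\lceil #1 \right\rceil}
\newcommand{\floor}[1]{\left\lfloor #1 \right\rfloor}
\newcommand{\head}[1]{\smallskip\noindent{\bf #1}\ }
\newcommand{\GF}{\mathrm{GF}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\MC}{\mathrm{MC}}
\newcommand{\spn}{\mathrm{span}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newenvironment{proof}{\noindent{\bf Proof}:}{\hfill\rule{6pt}{6pt}\medskip}

\title{{\bf Multiplicative Complexity of Explicit Boolean Functions
beyond the Degree Bound}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the number of AND gates needed to compute a Boolean function
of $n$ variables when XOR gates are free and the depth is unrestricted.
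Almost every function needs exponentially many, but the best lower bound
for an explicit family has been Schnorr's degree bound of $n-1$. We give
a polynomial time computable function that needs $\frac{3n}{2}-o(n)$ AND
gates. This solves the problem of exceeding the degree bound.

The function is one output bit of a power map of a finite field, and the
proofs use the method of substitution. We also obtain an explicit map
from $n$ bits to $n$ bits that needs $\frac{5n}{2}-o(n)$ AND gates, and we
show that our one-bit function needs $\frac{7n}{2}-o(n)$ gates over the
full binary basis.
\end{abstract}

\section{Introduction}

\subsection{The degree bound}
A circuit with $r$ AND gates on the inputs $X_1,\ldots,X_n$ is a sequence
of functions
\begin{equation}
g_j=A_jB_j \qquad 1\le j\le r
\label{eq:circuit}
\end{equation}
on $\GF(2)^n$, where $A_j$ and $B_j$ are affine combinations of
$X_1,\ldots,X_n,g_1,\ldots,g_{j-1}$. Each output is an affine combination
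of the inputs and the gates. The {\em multiplicative complexity} $\MC(f)$
is the least $r$ for which such a circuit computes $f$.
Schnorr~\cite{schnorr} proved the basic lower bound.
\begin{quote}
{\bf Theorem} {\it If $f$ has degree $k$ as a multilinear polynomial over
$\GF(2)$, then $\MC(f)\ge k-1$.}
\end{quote}

We recall a proof, since it shows what has to be overcome. By a {\em flat}
we mean a non-empty affine subspace. After fixing the variables outside a
monomial of top degree, we may assume that $k=n$, so that $f$ takes the
value $1$ an odd number of times. Go through the gates in order, keeping a
flat on which the earlier gates are affine and $f$ has an odd number of
ones. At gate $j$, the function $A_j$ is affine on the flat. Fix it to a
value that leaves an odd number of ones. This makes $g_j$ affine and costs
at most one dimension. At the end $f$ is affine, with an odd number of
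ones, on a flat of dimension at least $n-r$. Hence $n-r\le1$.

Each gate uses up a dimension, and there are only $n$ dimensions. So the
argument says nothing about circuits with $n$ or more AND gates.

\subsection{The problem of explicit functions}
Almost all functions have multiplicative complexity at least
$2^{n/2}-O(n)$~\cite{bpp}. It has been an open problem to exhibit a family
of functions $f_n:\GF(2)^n\to\GF(2)$ with
\[
\MC(f_n)>n-1
\]
(see e.g.\ Boyar, Find and Peralta~\cite{bfp}). We call a family
{\em explicit} if it can be evaluated in time polynomial in $n$.
\c{C}al{\i}k, S\"onmez Turan and Peralta~\cite{ctp} found by computer
search functions of six variables that need six AND gates. For maps with
$n$ outputs, Boyar and Find~\cite{bf} gave an explicit example that needs
at least $2n-3$ AND gates. They also proved a bound of $2.32n$ for such
maps when the circuit has a single layer of AND gates.

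\subsection{Substitution and dispersers}
Our starting point is the work of Radhakrishnan, Sen and
Vishwanathan~\cite{rsv} on the number of multiplication gates in a
$\Sigma\Pi\Sigma$ circuit for the second elementary symmetric polynomial.
Building on Shpilka and Wigderson~\cite{sw} and Shpilka~\cite{shpilka},
they argue in two stages. First, one linear equation per multiplication
gate makes the circuit constant on a subspace. Second, linear algebra shows
that the polynomial is constant on no subspace of that dimension. They
carry out both stages over $\GF(2)$.

We keep this plan, but look for a weaker property than constancy. For a
vector $s$, write $D_sf(x)=f(x)+f(x+s)$.
\begin{definition}
Let $1\le d\le n$. A function $f:\GF(2)^n\to\GF(2)$ is a {\em directional
disperser for dimension $d$} if, for every $s\ne0$, the function $D_sf$ is
non-constant on every flat of dimension at least $d$.
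\end{definition}
This is the disperser version of the directional affine extractors of
Gryaznov, Pudl\'ak and Talebanfard~\cite{gpt}, who introduced them to
study linear branching programs and constructed them for $d$ about $2n/3$.
Li and Zhong~\cite{lz} reached $d=o(n)$. Our main observation is that, to
make some derivative constant, about $n/2$ of the gates need no equation
at all.

Ordinary affine dispersers, where $f$ itself is non-constant on large
flats, have been used to bound the total number of gates of fan-in two.
Demenkov and Kulikov~\cite{dk} matched Blum's $3n-o(n)$ bound~\cite{blum}
in this way. Find, Golovnev, Hirsch and Kulikov~\cite{fghk} raised the
constant to $3+\frac1{86}$, and Li and Yang~\cite{ly} raised it to $3.1$.
These bounds count XOR gates too, and do not improve on the degree bound.

\subsection*{Organisation of this paper}
Section~\ref{sec:results} lists the bounds and outlines the methods.
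The function is constructed in Section~\ref{sec:construction}, and the
circuit lower bounds are proved in Section~\ref{sec:lower}.
Section~\ref{sec:conclusion} mentions some remaining questions.

\section{Our results}
\label{sec:results}
We construct explicit maps $F_n:\GF(2)^n\to\GF(2)^n$ for all large $n$.
Let $f_n$ be the first output bit of $F_n$. In our bounds below, every
$o(n)$ term is $O(n^{2/3}\log^{1/3}n)$. The previous bounds are the best
published ones that we know, for any explicit family.

\subsection{The number of AND gates}
\head{Bounds:}
\begin{center}
\renewcommand{\arraystretch}{1.5}
\begin{tabular}{|c|c|c|}
\hline
 & Our lower bounds & Previous lower bounds\\
\hline
One output & $\frac{3n}{2}-o(n)$ (Theorem~\ref{thm:mc})
 & $n-1$ \cite{schnorr}\\
$n$ outputs & $\frac{5n}{2}-o(n)$ (Corollary~\ref{cor:multi})
 & $2n-3$ \cite{bf}\\
\hline
\end{tabular}
\end{center}

\head{Proof Methods.} The first row is the main result. By the pigeonhole
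principle, two different inputs $x,x'$ present the same values to the last
$\floor{(n-1)/2}$ gates. We apply substitution only to the other gates.
Over $\GF(2)$, a product $AB$ becomes affine when any one of $A$, $B$,
$A+B$ is fixed, and one of these three always agrees on $x$ and $x'$. So we
can keep both points in the flat. On this flat the last gates cancel in the
derivative in direction $x+x'$, however complicated they are. Following a
difference through a circuit is familiar from differential cryptanalysis,
where the inputs that follow it often form a flat~\cite{dr}.

\subsection{Directional dispersers}
\head{Bounds:} Every non-zero linear combination of the outputs of $F_n$
is a directional disperser for dimension $O(n^{2/3}\log^{1/3}n)$
(Theorem~\ref{thm:disperser}).

\head{Proof Methods.} Like Ben-Sasson and Kopparty~\cite{bk}, we use the
trace of a monomial over a field of prime degree. Expanding the trace
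gives a $\Sigma\Pi\Sigma$ expression over that field. We then use
substitution a second time, to remove all products but one from its
derivative. This needs the products to be far from each other, which we
arrange by placing the ones of the exponent at the quadratic residues
modulo a prime. For one output, the function of Li and Zhong~\cite{lz}
could be used instead, with a larger error term.

\subsection{The total number of gates}
\head{Bounds:}
\begin{center}
\renewcommand{\arraystretch}{1.5}
\begin{tabular}{|c|c|c|}
\hline
 & Our lower bound & Previous lower bound\\
\hline
One output & $\frac{7n}{2}-o(n)$ (Theorem~\ref{thm:size})
 & $3.1n-o(n)$ \cite{ly}\\
\hline
\end{tabular}
\end{center}
We recall informal announcements of constants $4$ and above for other
functions, based on the cutwidth of the circuit graph. We have not been
able to verify them, and we do not claim that $7/2$ is the largest constant
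known. Such bounds do not concern the number of AND gates.

\head{Proof Methods.} We substitute constants and track a weighted count
of gates. Gates fed by a variable that occurs only once get a discount,
an idea of Zwick~\cite{zwick}. We also allow linear side conditions and
quadratic changes of variables. These are versions of the cyclic circuits
and delayed quadratic substitutions of~\cite{fghk}.

\section{The construction}
\label{sec:construction}

\subsection{A power map from quadratic residues}
Let $p$ and $q$ be primes such that
\begin{equation}
p\equiv3\bmod4,\qquad 2p\le q,\qquad p^3\ge5000\,q^2\ln q.
\label{eq:params}
\end{equation}
In particular $p\ge16$. Let $R\subseteq\{1,\ldots,p-1\}$ be the set of
quadratic residues modulo $p$, and let $k=|R|=(p-1)/2$. We use the
classical fact that $R$ is a difference set: each non-zero residue modulo
$p$ is a difference of two elements of $R$ in exactly $(p-3)/4$
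ways~\cite{hall}. Let $K=\GF(2^q)$, and define
\[
F(x)=\prod_{a\in R}x^{2^a},\qquad \Tr(x)=\sum_{i=0}^{q-1}x^{2^i}.
\]
We shall show that $f(x)=\Tr(\alpha F(x))$ is a directional disperser for
dimension $2p$ whenever $\alpha\ne0$.

Fix a $\GF(2)$-subspace $V\subseteq K$ of dimension at least $2p$, and a
non-zero $s\in V$. Let $V^*$ be the $K$-vector space of $\GF(2)$-linear
maps from $V$ to $K$. We call its elements {\em forms}; spans and
dimensions in $V^*$ are over $K$. For $j\in\mathbb Z_q$ put
$z_j(x)=(x/s)^{2^j}$, so that $z_j(s)=1$. For $i\in\mathbb Z_q$ define the
following subspaces of $V^*$:
\[
Y_i=\spn\{z_j: j\in i+R\},\qquad
U_i=\spn\{z_j-z_{j'}: j,j'\in i+R\}.
\]
Two distinct indices in $\mathbb Z_q$ are {\em neighbours} if their cyclic
distance is at most $p$.

\begin{lemma}
\label{lem:far}
\begin{enumerate}
\item For every $i$, $\dim Y_i=k$ and $\dim U_i=k-1$.
\item If $i,i'$ are neighbours, then $(i+R)\setminus(i'+R)$ has more than
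$p/4$ elements, and the forms $z_j$ with $j$ in this set are linearly
independent modulo $Y_{i'}$.
\item If $i\ne i'$, then $\dim(Y_i+Y_{i'})\ge k+p^2/(4q)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Any $2p$ consecutive forms $z_i,\ldots,z_{i+2p-1}$ are linearly
independent. Indeed, a dependence would give a non-zero polynomial of
degree at most $2^{2p-1}$ vanishing at the $|V|\ge2^{2p}$ distinct points
$z_i(v)$, $v\in V$. Part 1 follows.

If $i,i'$ are neighbours, then $(i+R)\cup(i'+R)$ lies in an interval of
$2p\le q$ indices. For $1\le t\le p$, the sets of integers $R$ and $t+R$
share at most $(p-3)/4$ elements. So each of $i+R$ and $i'+R$ has at least
$(p+1)/4$ elements outside the other. This gives part 2.

For part 3, put $\delta(i,i')=\dim(Y_i+Y_{i'})-k$. This is the dimension
of $Y_i$ modulo $Y_{i'}$, so it satisfies the triangle inequality.
Pointwise squaring is a semilinear bijection of $V^*$ that takes $z_j$ to
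$z_{j+1}$. Hence $\delta(i+1,i'+1)=\delta(i,i')$. Let $t=i'-i$ and
$M=\ceil{q/p}$. As $q$ is prime, the points $0,t,\ldots,(M-1)t$ of
$\mathbb Z_q$ are distinct, and two of them are at distance at most
$q/M\le p$. So $0$ and $mt$ are neighbours for some $1\le m<q/p$. By
part 2,
\[
\frac p4\le\delta(0,mt)\le m\,\delta(0,t)\le\frac qp\,\delta(i,i'),
\]
as required.
\end{proof}

\subsection{Isolating one product}
Let $H$ be a subspace of $V^*$; one should think of its elements as the
forms that have been set to zero. We say that $i$ {\em survives} $H$ if
$U_i\cap H=\{0\}$.

\begin{lemma}
\label{lem:isolate}
There is a subspace $H\subseteq V^*$ that exactly one index survives.
\end{lemma}
\begin{proof}
Start with $H=\{0\}$, which all $q$ indices survive, and add one form
$\ell$ at a time. If $i'$ is a survivor and $\ell\notin H+U_{i'}$, then
$i'$ survives the addition of $\ell$, while no $i$ with $\ell\in U_i$ does.
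Put $h=p^2/(8q)$. By (\ref{eq:params}), $1<h\le p/16$. Suppose that
$\dim H\le h$ and that there are $N\ge2$ survivors. We describe the next
step, which always leaves a survivor.

\head{Case 1: $N\ge2q/p$.} At most $q/p$ survivors have no surviving
neighbour, so at least $N/2$ have one. Let $i$ be such a survivor, with
surviving neighbour $i'$. By Lemma~\ref{lem:far}, at least
$p/4-h\ge p/8$ of the forms $z_j$, $j\in i+R$, are linearly independent
modulo $H+Y_{i'}$. The difference of any two of them lies in $U_i$ and not
in $H+U_{i'}$. This assigns to $i$ at least
$\frac12\cdot\frac p8(\frac p8-1)\ge p^2/256$ pairs $\{j,j'\}$, all at
cyclic distance less than $p$. There are at most $pq$ such pairs in
$\mathbb Z_q$. So some pair is assigned to at least $Np/(512q)$ survivors.
Add its form $z_j-z_{j'}$ to $H$; this removes all of them.

\head{Case 2: $N<2q/p$.} Take two survivors $i,i'$. If
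$U_i\subseteq H+U_{i'}$, then $\dim(Y_i+Y_{i'})\le k+h+1<k+2h$, contrary to
Lemma~\ref{lem:far}. So we can add a form of $U_i$ that is not in
$H+U_{i'}$. This removes $i$.

\smallskip
After $T$ steps of the first kind we have $1\le N\le qe^{-Tp/(512q)}$, so
$T\le512(q/p)\ln q$. There are at most $2q/p$ steps of the second kind. By
(\ref{eq:params}), the number of steps never exceeds $514(q/p)\ln q\le h$.
So the assumption $\dim H\le h$ holds throughout, and the process ends with
one survivor.
\end{proof}

\begin{lemma}
\label{lem:trace}
For every non-zero $\alpha\in K$, the function $f(x)=\Tr(\alpha F(x))$ is a
directional disperser for dimension $2p$.
\end{lemma}
\begin{proof}
Suppose that $s\ne0$ and that $D_sf$ is constant on a flat $w+V$ with
$\dim V\ge2p$. Since $D_sf(x+s)=D_sf(x)$, we may enlarge $V$ so that
$s\in V$. Expanding the trace gives
\[
f(x)=\sum_{i\in\mathbb Z_q}c_i\prod_{a\in R}z_{i+a}(x),\qquad
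c_i=(\alpha F(s))^{2^i}\ne0.
\]
For any additive maps $\ell_1,\ldots,\ell_k:K\to K$,
\[
D_{v_1}\cdots D_{v_k}\prod_{a=1}^k\ell_a(x)
=\sum_{T\subseteq[k]}\prod_{a=1}^k\ell_a\Big(x+\sum_{b\in T}v_b\Big)
=\det\big(\ell_a(v_b)\big)_{a,b}.
\]
To see this, expand the products. A term that omits some $v_b$ occurs an
even number of times. The other terms form the permanent, which equals the
determinant in characteristic two.

Take $v_1=s$ and any $v_2,\ldots,v_k\in V$. By assumption
$D_{v_1}\cdots D_{v_k}f(w)=0$. In the determinant for the $i$th product,
the column of $s$ consists of ones. Subtract the row of $z_{i+1}$ (note
that $1\in R$) from the other rows, and expand along this column. Since
$v_2,\ldots,v_k$ are arbitrary, we obtain the following identity in the
exterior algebra of $V^*$:
\begin{equation}
\sum_{i\in\mathbb Z_q}c_i\,\omega_i=0,\qquad\mbox{where}\quad
\omega_i=\bigwedge_{a\in R\setminus\{1\}}(z_{i+a}-z_{i+1}).
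\label{eq:wedge}
\end{equation}
Here $\omega_i$ is the exterior product of a basis of $U_i$. Let $\eta$ be
the exterior product of a basis of the subspace $H$ of
Lemma~\ref{lem:isolate}. Then $\omega_i\wedge\eta\ne0$ exactly when $i$
survives $H$. Multiplying (\ref{eq:wedge}) by $\eta$ leaves exactly one
non-zero term, a contradiction.
\end{proof}

It remains to choose the parameters.
\begin{theorem}
\label{thm:disperser}
For all large $n$ there is an explicit map $F_n:\GF(2)^n\to\GF(2)^n$ such
that every non-zero linear combination of its outputs is a directional
disperser for dimension $O(n^{2/3}\log^{1/3}n)$.
\end{theorem}
\begin{proof}
Let $q$ be the least prime with $q\ge n$; then $q\le2n$. Let $p$ be the
least prime congruent to $3\bmod4$ with $p^3\ge5000q^2\ceil{\log_2q}$. By
the prime number theorem for arithmetic progressions,
$p=O(n^{2/3}\log^{1/3}n)$, so (\ref{eq:params}) holds for large $n$. An
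irreducible polynomial of degree $q$ over $\GF(2)$, and hence a basis of
$K$, can be found deterministically in time polynomial in
$q$~\cite{shoup}. Let $F_n$ consist of the first $n$ coordinates of $F$,
restricted to the span of the first $n$ basis vectors. It is computable in
polynomial time. Every non-zero $\GF(2)$-linear functional on $K$ has the
form $y\mapsto\Tr(\alpha y)$ with $\alpha\ne0$, and the disperser property
passes to subspaces. Now apply Lemma~\ref{lem:trace}.
\end{proof}

\section{Lower bounds}
\label{sec:lower}

\subsection{Preliminaries}
A {\em direction} of a flat $W$ is a vector $s$ with $W+s=W$. Both lower
bounds use the following form of substitution, which preserves a chosen
direction.

\begin{lemma}
\label{lem:keep}
Let $A,B$ be affine functions on a flat $W$ over $\GF(2)$, and let
$x,x'\in W$. There is a flat $W'\subseteq W$ of codimension at most one
that contains $x$ and $x'$, and on which $AB$ is affine.
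\end{lemma}
\begin{proof}
If $A(x)\ne A(x')$ and $B(x)\ne B(x')$, then $A+B$ agrees on $x$ and $x'$.
So one of $A$, $B$, $A+B$ takes the same value $c$ at both points. Let $W'$
be the part of $W$ where it equals $c$. On $W'$ the product $AB$ equals
$cB$, $cA$ or $(1+c)A$ respectively.
\end{proof}

\subsection{Lower bounds for AND gates}
\begin{lemma}
\label{lem:flat}
Let $f:\GF(2)^n\to\GF(2)$ be computed by the circuit (\ref{eq:circuit}),
and let $0\le t\le r$ satisfy $2t<n$. Then for some $s\ne0$, the function
$D_sf$ is constant on a flat of dimension at least $n-r+t$.
\end{lemma}
\begin{proof}
We find the direction first, and the flat afterwards.

\head{Goal 1: Finding the direction.} The functions $A_j,B_j$ with $j>r-t$
together take at most $2^{2t}<2^n$ values. So there are inputs $x\ne x'$
such that
\begin{equation}
A_j(x)=A_j(x'),\qquad B_j(x)=B_j(x')\qquad\mbox{for } r-t<j\le r.
\label{eq:collision}
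\end{equation}
Put $s=x+x'$.

\head{Goal 2: Finding the flat.} Let $W_0=\GF(2)^n$. Suppose that
$j\le r-t$, that $W_{j-1}$ contains $x$ and $x'$, and that
$g_1,\ldots,g_{j-1}$ are affine on $W_{j-1}$. Then so are $A_j$ and $B_j$.
Lemma~\ref{lem:keep} gives a flat $W_j\subseteq W_{j-1}$ of codimension at
most one, containing $x$ and $x'$, on which $g_j$ is affine. Put
$W=W_{r-t}$. Then $\dim W\ge n-r+t$, and $s$ is a direction of $W$.

\head{Claim} For every $j$, the function $D_sg_j$ is constant on $W$.

\smallskip
For $j\le r-t$ this holds because $g_j$ is affine on $W$. Let $j>r-t$, and
assume the claim for the earlier gates. The functions $A_j$ and $B_j$ are
affine combinations of inputs and earlier gates, so $D_sA_j$ and $D_sB_j$
are constant on $W$. By (\ref{eq:collision}) they vanish at the point $x$
of $W$, and hence on all of $W$. Thus $A_j(w+s)=A_j(w)$ and
$B_j(w+s)=B_j(w)$ for every $w\in W$. It follows that $D_sg_j=0$ on $W$,
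which proves the claim.

As $f$ is an affine combination of inputs and gates, $D_sf$ is constant
on $W$.
\end{proof}

This gives the main result.
\begin{theorem}
\label{thm:mc}
If $f:\GF(2)^n\to\GF(2)$ is a directional disperser for dimension $d$, then
$\MC(f)\ge\ceil{\frac{3n}2}-d$. In particular, the explicit function $f_n$
satisfies
\[
\MC(f_n)\ge\frac{3n}2-O(n^{2/3}\log^{1/3}n).
\]
\end{theorem}
\begin{proof}
Apply Lemma~\ref{lem:flat} with $r=\MC(f)$ and
$t=\min(r,\floor{(n-1)/2})$. The flat must have dimension less than $d$, so
$r-t\ge n-d+1>0$. Hence $t=\floor{(n-1)/2}$, and
$r\ge n-d+\ceil{n/2}$. For $f_n$, use Theorem~\ref{thm:disperser}.
\end{proof}

\begin{corollary}
\label{cor:multi}
$\MC(F_n)\ge\frac{5n}2-O(n^{2/3}\log^{1/3}n)$.
\end{corollary}
\begin{proof}
Take a circuit for $F_n$ with $r$ AND gates; by Theorem~\ref{thm:mc},
$r\ge n$ for large $n$. The coefficients of the last $n-1$ gates in the $n$
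outputs form $n$ vectors in $\GF(2)^{n-1}$, which are linearly dependent.
So some non-zero linear combination of the outputs is computed by the first
$r-n+1$ gates. Apply Theorems~\ref{thm:disperser} and~\ref{thm:mc} to it.
\end{proof}

\subsection{Lower bounds for the full binary basis}
In this subsection a gate has two inputs and may compute any function of
them, and all gates are counted. A gate that depends on both inputs $u,v$
is either an {\em XOR gate} $u+v+c$ or an {\em AND gate} $(u+a)(v+b)+c$. In
the second case, setting $u=a$ makes the gate constant, and we say that it
{\em kills} the gate. Fix a directional disperser $f:\GF(2)^n\to\GF(2)$ for
dimension $d$.

\begin{definition}
A {\em network} has a finite set of variables and three kinds of
{\em items}.
\begin{enumerate}
\item {\em Equations:} affine equations over $\GF(2)$ in at most three
variables each. Their common solution set $Z$ must be non-empty.
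\item {\em Pairs} $(u,v)$, whose two inputs are variables or constants.
\item {\em Gates}, forming a circuit on the variables and constants. The
output is a gate, a variable or a constant, possibly negated.
\end{enumerate}
There must be an injective map $\phi:Z\to\GF(2)^n$ such that the output
equals $f\circ\phi$ on $Z$, and each coordinate of $\phi$ is an affine
combination of the variables and the products $uv$ of the pairs. The
{\em dimension} of the network is $\dim Z$.
\end{definition}

A variable is {\em private} if it occurs exactly once in the network, and
this occurrence is as the input of a gate. (Being the output counts as an
occurrence.) A pair has weight $3$ and an equation has weight $2$. A gate
has weight $1$ if it has a private input, and weight $2$ otherwise. For
$0\le m\le n$, let $\mu(m)$ be the least total weight of a network of
dimension $m$. Such networks exist: fix $n-m$ inputs of a circuit for $f$.

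An item is {\em degenerate} if it is an equation in at most two variables,
a pair or gate with a constant input or two equal inputs, or a gate that
ignores an input. We {\em remove} a degenerate item as follows.
\begin{itemize}
\item A gate is replaced by a constant or by one of its inputs, possibly
negated.
\item A pair is dropped, since its product is affine.
\item An equation is dropped if it is trivial. Otherwise it is solved for
one variable, which is then replaced everywhere.
\end{itemize}
Negations are absorbed into the other items, the output and $\phi$. Removal
preserves the dimension, and other degenerate items stay degenerate. No
other item gains weight, because a private variable can acquire new
occurrences only when its own gate is removed.

Suppose we set a variable that is non-constant on $Z$ to a constant. The
dimension drops by one, and every item containing the variable can be
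removed. If the substitution kills a gate, the successors of that gate can
be removed too. The weight falls by at least the original weight of the
removed items.

\begin{lemma}
\label{lem:step}
If $4d+24\le m\le n$, then $\mu(m-1)\le\mu(m)-7$.
\end{lemma}
\begin{proof}
Suppose not. Among the networks of dimension $m$ and weight $\mu(m)$, choose
one that minimises, in this order, the number of gates, the number of wires
from gates to gates, and the number of variables. No substitution for a
single variable can save weight $7$.

By minimality, no item is degenerate, no variable is constant on $Z$, and
every gate other than the output has a successor. Also, no XOR gate has two
variables as inputs. For if one of them were private, we could take the
value of the gate as a variable in its place and delete the gate. If
neither were private, we could replace the gate by a new variable and an
equation, which does not increase the weight and reduces the number of
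gates.

\head{Claim} Let $Z'\subseteq Z$ be a flat of codimension at most two. The
output is not affine on $Z'$. Nor is it invariant on $Z'$ under a non-zero
direction $s$ of $Z'$ that changes at most two variables.

\smallskip
To prove the claim, let $e_v$ be the number of equations containing the
variable $v$. Then $e_v\le3$, or fixing $v$ would save $8$. A variable in a
pair lies in at most one further pair or equation, or fixing it would save
$3+2+2$. So the pairs are the edges of a disjoint union of paths and
cycles. Each equation has exactly three variables, and therefore
\[
m\ge\sum_v\left(1-\frac{e_v}3\right).
\]
All terms of the sum are non-negative. A path on $j\ge2$ vertices
contributes at least $2j/3$, and has a vertex cover of size $\floor{j/2}$.
A cycle on $j\ge2$ vertices contributes $j$, and has a vertex cover of size
at most $2j/3$. So some set $C$ of at most $3m/4$ variables meets every
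pair.

Take $z\in Z'$. If the output is affine on $Z'$, fix the variables of $C$
to their values at $z$. If it is invariant under $s$, fix in this way only
those variables of $C$ that $s$ does not change. At most four pairs contain
a variable changed by $s$; apply Lemma~\ref{lem:keep} to each of them, with
the points $z$ and $z+s$. In both cases we obtain a flat of dimension at
least $m/4-6\ge d$ on which $\phi$ is affine and injective. Its image is a
flat on which $f$ is affine, or invariant under a non-zero direction. This
contradicts the disperser property, and proves the claim.

\head{The first gate.} By the claim, the output is a gate. Let $G$ be the
first gate in a topological order. It is an AND gate on two variables
$A,B$. It is not the output, again by the claim, so it has a successor. The
values $(A,B)$ range over all of $\GF(2)^2$ on $Z$. Otherwise $A+B$ would
be constant, and $G$ could be removed like a gate with two equal inputs.

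If an AND gate has a private input $y$, then its other input is neither a
variable nor $G$. Otherwise we could kill the gate by fixing at most two
variables other than $y$, and the output would be invariant under flipping
$y$. Hence $A$ and $B$ are not private. Since no XOR gate has two variables
as inputs, it also follows that every gate with input $A$ or $B$ has
weight~$2$.

No successor of $G$ has $A$ or $B$ as an input. Such a gate computes a
function of $A$ and $B$, so it could be fed by $A$ and $B$ directly. This
would keep the weight and the number of gates, and reduce the number of
wires between gates.

Killing $G$ by fixing $A$ removes the items containing $A$ and the
successors of $G$, and these are all distinct. If $A$ lay in three items,
we would save at least $2+2+2+1$. So $A$ lies in exactly one item $P$
besides $G$. Likewise $B$ lies in exactly one item $Q$ besides $G$.

\head{The items $P$ and $Q$.} If $P$ were a pair, then after killing $G$ by
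fixing $B$ the output would be invariant under flipping $A$. So $P$ is not
a pair, and by symmetry neither is $Q$.

Suppose that $P=Q$ is an equation. Then flipping both $A$ and $B$ is a
direction of $Z$. On one of the two hyperplanes $A+B=c$ the gate $G$ is
constant, and there the output is invariant under this direction. Suppose
instead that $P=Q$ is a gate, necessarily an AND gate. Each of $G$ and $P$
is constant on three of the four values of $(A,B)$, so there are two values
on which both are constant. These two values define a hyperplane of $Z$, on
which the output is invariant under exchanging them. Both cases contradict
the claim, so $P\ne Q$.

Now kill $G$ by fixing $A$, and remove $G$, $P$ and the successors of $G$.
Of these only $G$ contains $B$, and it is replaced by a constant. So $B$
now occurs exactly once, in $Q$. If $Q$ is a gate, its weight has fallen
from $2$ to $1$. If $Q$ is an equation, it merely expresses $B$ through
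other variables, and we can delete both $Q$ and $B$. We save at least
$2+2+1$, plus the total weight of the successors of $G$. As the saving is
less than $7$, the gate $G$ has a single successor $S$, of weight $1$.

\head{A change of variables.} Return to the network before the
substitution. The inputs of $S$ are $G$ and a private variable $y$. We saw
that $S$ cannot then be an AND gate, so $S=y+G+c$. Replace $y$ by a new
variable $y'$ standing for the value of $S$, delete $G$ and $S$, and add
the pair $(A,B)$. The variable $y$ was in no equation, so this change of
variables is a bijection of $Z$. It was in no pair, and it equals $y'+AB$
plus an affine function of $A$ and $B$, so $\phi$ keeps the required form.
We have exchanged items of weight $2+1$ for one of weight $3$, and no other
item has gained weight. The new network has dimension $m$ and fewer gates.
This contradicts our choice.
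\end{proof}

\begin{theorem}
\label{thm:size}
Every circuit of fan-in two that computes a directional disperser for
dimension $d$ on $n$ variables has at least $\frac72(n-4d-23)$ gates. In
particular, $f_n$ needs $\frac{7n}2-O(n^{2/3}\log^{1/3}n)$ gates.
\end{theorem}
\begin{proof}
A circuit for $f$ with $g$ gates is a network of dimension $n$ and weight
at most $2g$. Weights are non-negative, so repeated use of
Lemma~\ref{lem:step} gives $2g\ge\mu(n)\ge7(n-4d-23)$.
\end{proof}

\section{Conclusion and open problems}
\label{sec:conclusion}
Substitution can handle more multiplication gates than there are variables,
if it is used to make a derivative constant and the direction is chosen
beforehand. This gives an explicit Boolean function whose multiplicative
complexity exceeds the degree bound by $\frac n2-o(n)$.

We have not shown that $3/2$ is the best constant that follows from the
disperser property, and we have no matching upper bound for $f_n$. It would
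be interesting to reach $2n$, and to prove Theorem~\ref{thm:mc} for a more
familiar function, such as one bit of the inverse in $\GF(2^n)$. A
superlinear bound would give a superlinear bound for general Boolean
circuits, and seems to need different ideas.

\end{document}
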